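# The Helffer–Nier conjecture is false: a sharp Hölder threshold 4/7 for hypocoercivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the Helffer–Nier conjecture that the kinetic Fokker–Planck operator has compact resolvent whenever the Witten Laplacian does. We also show that the Poincaré inequality does not imply hypocoercivity. We then find the exact regularity at which both statements become true. In dimension $d\ge2$, consider smooth perturbations with finite $C^\alpha$ norm of a standard potential such as $|x|^2/2$. Both statements hold for all such perturbations if and only if $\alpha>4/7$. Above the threshold, the Poincaré inequality gives the short-time law $1-\|e^{-tK}\|\asymp t^3$. At the threshold, an arbitrarily small perturbation can make $\|e^{-tK}\|=1$ for all $t$.

## 1. Introduction

Let $V\in C^\infty(\mathbb R^d)$ be real and let $\gamma$ be the standard Gaussian measure. Put $\mu=\mu_V=e^{-V}dx$ and $\nu=\mu\otimes\gamma$. Define
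$$X_V=v\cdot\nabla_x-\nabla V\cdot\nabla_v,\qquad N=-\Delta_v+v\cdot\nabla_v,$$
$$K_V=X_V+N\ \text{ on }L^2(\nu),\qquad L_V=-\Delta+\nabla V\cdot\nabla\ \text{ on }L^2(\mu).$$
These are unitarily equivalent to the Kramers–Fokker–Planck operator $X_V-\Delta_v+|v|^2/4-d/2$ and the Witten Laplacian $-\Delta+|\nabla V|^2/4-\Delta V/2$.

When $\mu$ is finite, let $\|\cdot\|_\perp$ be the operator norm on functions of mean zero. We call $K_V$ *hypocoercive* if $\|e^{-tK_V}\|_\perp\le Ce^{-\lambda t}$ for some $\lambda>0$. The Poincaré inequality is
$$\inf_c\|g-c\|_{L^2(\mu)}\le C\|\nabla g\|_{L^2(\mu)}.\tag{P}$$

Achleitner, Arnold, Mehrmann and Nigsch [1, Lemma 2.6, Theorems 4.1 and 4.6] characterized hypocoercivity for *bounded* generators $R-J$, with $R\ge0$ and $J$ skew-adjoint. It holds if and only if a finite sum of squares of $\sqrt R$ and its iterated commutators with $J$ is coercive. If $m$ commutators are needed, the propagator norm is $1-ct^{2m+1}+o(t^{2m+1})$.

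Their motivating application is the Fokker–Planck equation. There $N=\nabla_v^*\nabla_v$ and $[\nabla_v,X_V]=\nabla_x$. So the corresponding condition with $m=1$ is coercivity of $\|\nabla_vh\|^2+\|\nabla_xh\|^2$ modulo constants, which is equivalent to (P). This raises the first question below. The second is its spectral counterpart.

**(Q1)** Is $K_V$ hypocoercive if and only if (P) holds?

**(Q2)** (Helffer–Nier [14, Conjecture 1.2].) Does $K_V$ have compact resolvent if and only if $L_V$ does?

### Previous results

The "only if" parts are known. Call a smooth potential $U$ *tame* if for every $\varepsilon>0$,
$$|\nabla^2U|\le\varepsilon|\nabla U|^2+C_\varepsilon .$$

After work of Hérau–Nier [15] and Helffer–Nier [14], Villani [22] answered (Q1) positively when $|\nabla^2V|\le C(1+|\nabla V|)$. Camrud, Herzog, Stoltz and Gordina [7] and Chen, Grothaus and Pfohl [9] treated confining tame potentials, including singular ones. Potentials with Hessian bounded below are treated in [8, 10]. The short-time law is studied for linear drifts in [5] and for families of bounded modes in [2].

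Li proved the conjecture (Q2) when $|\nabla^2V|\le C(1+|\nabla V|)^s$ with $s<4/3$ [17], and gave compactness criteria using one-sided Hessian bounds [18]. Ben Said [6] treated a class of polynomials. See [4, Remark 1.21] for a recent account. To my knowledge both questions were open in general.

### Results

Write $\|W\|_{C^\alpha}=\sup|W|+[W]_\alpha$, where $[W]_\alpha$ is the Hölder seminorm on $\mathbb R^d$. All potentials below are smooth, so this norm measures uniform regularity.

**Theorem 1.** *Let $d\ge1$ and $4/7<\alpha<1$. Let $V=U+W$, where $U$ is tame, $W$ is smooth and $\|W\|_{C^\alpha}<\infty$.*

*(a) $K_V$ has compact resolvent if and only if $L_V$ does.*

*(b) If $\mu_V$ is finite, then $K_V$ is hypocoercive if and only if (P) holds. In that case*
$$1-Ct^3\le\|e^{-tK_V}\|_\perp\le1-ct^3\qquad(0\le t\le1),$$
*where $c>0$ depends only on $U$, $\alpha$ and an upper bound for $\|W\|_{C^\alpha}$.*

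**Theorem 2.** *Let $d\ge2$, $U\in C^\infty(\mathbb R^d)$ and $\varepsilon>0$. There is a smooth $W$ with $\|W\|_{C^{4/7}}<\varepsilon$ such that, for $V=U+W$, some orthonormal sequence $h_n\in C_c^\infty$ satisfies $\|K_Vh_n\|\to0$. In particular $K_V$ does not have compact resolvent. If $\mu_V$ is finite, then $\|e^{-tK_V}\|_\perp=1$ for all $t\ge0$.*

A bounded $W$ replaces the norms of $L^2(\mu)$ and $H^1(\mu)$ by equivalent ones. It therefore preserves both (P) and compactness of the resolvent of $L_U$. Taking $U=|x|^2/2$ in Theorem 2 answers (Q1) and (Q2) negatively. It also shows that the range of $\alpha$ in Theorem 1 is exact for $d\ge2$, endpoint included.

If the potential is allowed to have deep wells, there are elementary counterexamples. One is a polynomial.

**Theorem 3.** *(a) For $V=x_1^2x_2^2-x_1^4x_2^4$ on $\mathbb R^2$, and for $V=x^2/2+\cos(x^3)$ on $\mathbb R$, the operator $L_V$ has compact resolvent and $K_V$ does not.*

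*(b) There is a smooth $V\ge x^2/2$ on $\mathbb R$ for which (P) holds and $K_V$ is not hypocoercive.*

### Where 4/7 comes from

The following heuristic is not used in the proofs. Cut circular grooves of depth $\delta$, width $\ell\delta$ and radius about $\ell$ into the potential. They guide particles whose radial velocity is at most $\sqrt\delta$, as in channeling by bent crystals [21]. The noise frees such a particle after time $\delta$, by which time it has turned through the angle $\delta/\ell$. So the direction of motion diffuses at rate
$$\sqrt\delta\cdot\delta^{-1}(\delta/\ell)^2=\delta^{3/2}/\ell^2.$$
This is of order one when $\ell=\delta^{3/4}$, that is, when depth $=$ width$^{4/7}$. Superposing many such scales makes this diffusion arbitrarily strong, which stops transport in $x$.

## 2. Standard facts

All operators are real, so we may work with real functions.

The closure of $K_V$ on $C_c^\infty$ is maximal accretive, with domain $\{h\in L^2(\nu):K_Vh\in L^2(\nu)\}$ [14, Proposition 5.5]. On this domain $\langle K_Vh,h\rangle=\|\nabla_vh\|^2$. The formal adjoint $K_V^\dagger=-X_V+N$ is conjugate to $K_V$ by $v\mapsto-v$. Both $K_V$ and $\partial_t+K_V$ are hypoelliptic [16]. The operator $L_V$ is essentially self-adjoint on $C_c^\infty$. The field $X_V$ annihilates $H_V=|v|^2/2+V$.

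For $g\in C_c^\infty(\mathbb R^d_x)$ we have $\|K_Vg\|=\|\nabla g\|$. Hence a compact resolvent for $K_V$ makes the embedding $H^1(\mu)\subset L^2(\mu)$ compact. Likewise hypocoercivity, which makes $K_V$ invertible on functions of mean zero, implies (P). These are the "only if" parts of Theorem 1.

We use the Gaussian inequality
$$\int|v|^2h^2\,d\gamma\le C_d\int(h^2+|\nabla_vh|^2)\,d\gamma.\tag{1}$$

We also use Whitney covers. Let $S\subset\mathbb R^m$ be closed and let $r:S\to(0,1]$ be $\frac1{100}$-Lipschitz. There is a locally finite family of balls $B_i=B(z_i,r(z_i))$, $z_i\in S$, such that the $\frac12B_i$ cover $S$ and the $2B_i$ have overlap at most $C_m$. There are nonnegative $\chi_i\in C_c^\infty(B_i)$ with $\sum\chi_i=1$ near $S$ and $|\nabla\chi_i|\le C_m/r(z_i)$.

## 3. Proof of Theorem 3

A kinetic particle needs a time of order one to gain energy, however narrow its well is. Slow energy exchange also obstructs compactness in oscillator chains [13].

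Fix a smooth $\theta$ equal to $1$ on $(-\infty,1/16]$ and to $0$ on $[1/8,\infty)$. For any constant $E$,
$$K_V\,\theta(H_V-E)=(|v|^2-d)\,\theta'(H_V-E)-|v|^2\theta''(H_V-E).\tag{2}$$

**The polynomial.** Write $V=G(x_1x_2)$ with $G(s)=s^2-s^4$. The operator $-\partial_s^2+G'^2/4-G''/2$ is nonnegative and has discrete spectrum. Its kernel is trivial because $e^{-G/2}\notin L^2$. Thus $\int u'^2e^{-G}\ge c\int u^2e^{-G}$ on $C_c^\infty(\mathbb R)$. Rescaling this inequality in each variable separately gives
$$\int|\nabla u|^2d\mu\ge c\int|x|^2u^2d\mu,\qquad u\in C_c^\infty(\mathbb R^2).$$
By Rellich's theorem, $L_V$ has compact resolvent.

On $D=\{|x_1x_2|<2^{-1/2}\}$ we have $V\ge0$, and $V=1/4$ on $\partial D$. For $0\ne\chi\in C_c^\infty(0,1)$, the functions $h_n=1_D\,\chi(x_1-n)\theta(H_V)$ therefore lie in $C_c^\infty$. Their supports are disjoint and have $\nu$-measure $O(1/n)$. Also $\|h_n\|^2\ge c/n$, and $|K_Vh_n|\le C$ by (2). So $\|K_Vh_n\|\le C\|h_n\|$, and the resolvent is not compact.

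**The oscillating potential.** $L_V$ has compact resolvent because $V-x^2/2$ is bounded. Let $x_n=(2\pi n)^{1/3}$ and $I_n=(x_n,x_{n+1})$. The oscillation of $x^2/2$ on $I_n$ tends to zero. The function $h_n=1_{I_n}\theta(H_V-x_n^2/2+1)$ is smooth and is supported in $|v|\le1$. For large $n$ it equals $1$ on a fixed fraction of $I_n\times[-1,1]$. By (2), $\|K_Vh_n\|\le C\|h_n\|$ again.

**Part (b).** Take $\beta\in C_c^\infty(-1,1)$ with $0\le\beta\le\beta(0)=1$, and let
$$V=x^2/2+\sum_{n\ge2}n^3\beta\big(e^{2n^3}(x-n)\big).$$
Then $e^V-e^{x^2/2}$ is nonnegative and integrable. Hence $\sup_{x>0}\int_x^\infty e^{-V}\int_0^xe^V<\infty$, and likewise for $x<0$. By Muckenhoupt's criterion [19], (P) holds.

The functions $h_n=1_{(n,n+1)}\theta(H_V-n^3+1)$ are smooth and have disjoint supports. They satisfy $\|h_n\|^2\ge ce^{-(n+1)^2/2}$ and, by (2), $\|K_Vh_n\|^2\le Cn^8e^{-n^3}$. After normalization, $h_n\rightharpoonup0$ and $\|e^{-tK_V}h_n-h_n\|\le t\|K_Vh_n\|\to0$. So $\|e^{-tK_V}\|_\perp=1$. ∎

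## 4. An estimate for the force of a Hölder potential

In this section either $T=v\cdot\nabla_x$ on $\mathbb R^{2d}$, or $T=\partial_t+v\cdot\nabla_x$ on $\mathbb R^{1+2d}$. The Fourier variables of $(t,x,v)$ are $(\tau,\xi,\zeta)$, with $\tau=0$ in the first case. Let $\|f\|_s$ be the Lebesgue $L^2$ norm of $(1-\Delta_v)^{s/2}f$. Let $f_{\ge k}$ and $f_{<k}$ be the sharp Fourier cutoffs to $|\xi|\ge k$ and $|\xi|<k$.

Fix $\alpha\in(4/7,1)$. Choose $\sigma\in(1/2,1]$ so that
$$\tfrac47<\alpha':=\tfrac27\big(\sigma+\tfrac32\big)<\alpha .$$
Define $\|\psi\|_Z=\|\psi\|_{1+\sigma}+\||D_x|^{3/7}\psi\|_0$. The dual norm satisfies $\|f\|_{Z'}\le\|f\|_{-1}$.

**Lemma 4 (approximate division).** *Let $0<\eta\le1$ and $\|\phi\|_\sigma<\infty$, with $\phi=\phi_{\ge k}$ for some $k>0$. Then $\phi=Tp+e$, where $p=p_{\ge k}$ and*
$$\|e\|_{-1}\le C\eta^{3/2}\|\phi\|_\sigma,\qquad\||D_x|p\|_m\le C\eta^{-1/2-m}\|\phi\|_\sigma\quad(0\le m\le2).$$
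*The constant depends only on $d$ and $\sigma$.*

*Proof.* Let $\omega=\xi/|\xi|$. In Fourier variables $T=-|\xi|(\omega\cdot\nabla_\zeta-i\tau/|\xi|)$. The function
$$I=\int_0^\infty e^{is\tau/|\xi|}\,\hat\phi(\tau,\xi,\zeta-s\omega)\,ds$$
solves $(\omega\cdot\nabla_\zeta-i\tau/|\xi|)I=\hat\phi$. Since $\sigma>1/2$, Cauchy–Schwarz bounds $|I|^2$ on each line parallel to $\omega$ by $C$ times the integral of $(1+|\zeta|^2)^\sigma|\hat\phi|^2$ over that line. Therefore
$$\|I\,1_{|\zeta|\le2/\eta}\|_{L^2}\le C\eta^{-1/2}\|\phi\|_\sigma .$$

Take $\theta\in C_c^\infty(\{|\zeta|<2\})$ equal to $1$ for $|\zeta|\le1$, and put $\hat p=-|\xi|^{-1}\theta(\eta\zeta)I$. The bound on $p$ follows. The error is
$$\hat e=(1-\theta(\eta\zeta))\hat\phi-\eta\,(\omega\cdot\nabla\theta)(\eta\zeta)\,I .$$
It is supported in $|\zeta|\ge1/\eta$, and its $L^2$ norm is at most $C(\eta^\sigma+\eta^{1/2})\|\phi\|_\sigma$. ∎

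The next lemma is the main estimate. Its frequency splitting is in the spirit of paracontrolled calculus [12].

**Lemma 5.** *For $W\in C_c^\infty(\mathbb R^d)$ and $f\in C_c^\infty$,*
$$\|\nabla W\cdot\nabla_vf\|_{Z'}\le C\|W\|_{C^\alpha}\big(\|f\|_1+\|Tf\|_{Z'}\big).$$

*Proof.* Let $\|W\|_{C^\alpha}=\|\psi\|_Z=1$. Take a Littlewood–Paley decomposition $W=W_0+\sum_{k=1,2,4,\dots}W_k$. Here $|\nabla W_0|\le C$, while $W_k$ has frequencies in $k/2\le|\xi|\le2k$ and $|\nabla W_k|\le Ck^{1-\alpha}$. The term $W_0$ contributes at most $C\|f\|_1$. For $k\ge1$,
$$\langle\nabla W_k\cdot\nabla_vf,\psi\rangle=\langle\nabla W_k\cdot\nabla_vf,\psi_{\ge k/4}\rangle-\langle f,\phi\rangle,\qquad\phi=\nabla W_k\cdot\nabla_v\psi_{<k/4}.$$
The first term is at most $Ck^{1-\alpha}k^{-3/7}\|f\|_1=Ck^{4/7-\alpha}\|f\|_1$.

We have $\phi=\phi_{\ge k/4}$ and $\|\phi\|_\sigma\le Ck^{1-\alpha}$. Lemma 4 with $\eta=k^{-2/7}$ gives $\phi=Tp+e$ with
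$$\|e\|_{-1}\le Ck^{4/7-\alpha},\qquad\|p\|_Z\le C\big(k^{-1}\eta^{-3/2-\sigma}+k^{-4/7}\eta^{-1/2}\big)k^{1-\alpha}\le Ck^{\alpha'-\alpha}.$$
So $|\langle f,\phi\rangle|\le Ck^{\alpha'-\alpha}(\|f\|_1+\|Tf\|_{Z'})$. These bounds are summable over dyadic $k$. ∎

We also need a velocity averaging estimate, in the tradition of [11].

**Lemma 6.** *For $f\in C_c^\infty$, $k\ge1$ and $0<\eta\le1$,*
$$\|f_{\ge k}\|_0^2\le C\|f\|_1\Big(\eta^{3/2}\|f\|_1+\eta^{-5/2}\min\big\{k^{-4/7}\|Tf\|_{Z'},\,k^{-1}\|Tf\|_{-1}\big\}\Big).\tag{3}$$
*A family of smooth functions supported in a fixed compact set, with $\|f\|_1+\|Tf\|_{Z'}$ bounded, is precompact in $L^2$.*

*Proof.* Apply Lemma 4 to $\phi=f_{\ge k}$ and use $\|\phi\|_0^2=\langle f,e\rangle-\langle Tf,p\rangle$. This gives (3).

For a family as stated, $\hat f$ is uniformly small in $L^2$ for large $|\xi|$ by (3), and for large $|\zeta|$ by the bound on $\|f\|_1$. On sets where $\xi$ and $\zeta$ are bounded, $\tau\hat f$ is bounded in $L^2$, because $\partial_tf=Tf-\operatorname{div}_x(vf)$. The Kolmogorov–Riesz criterion applies. ∎

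By mollification and truncation, (3) extends to all $f$ with bounded support in $v$ and $\|f\|_1+\|Tf\|_{-1}<\infty$.

**Proposition 7 (stability).** *Let $B_2\subset\mathbb R^d$ be the ball of radius $2$, let $D\subset\mathbb R\times B_2$ be open, and let $F\in\mathbb R^d$. Let $V_n$ be smooth with $V_n\to F\cdot x$ in $C^\alpha(B_2)$. Let $h_n$ be smooth on $D\times\mathbb R^d$, with $h_n$ and $\nabla_vh_n$ bounded in $L^2_{\rm loc}$, and*
$$(\partial_t+X_{V_n})h_n=a_n+\operatorname{div}_vb_n,\qquad a_n,b_n\to0\ \text{ in }L^2_{\rm loc}.$$
*Then a subsequence converges in $L^2_{\rm loc}$ to a solution of $(\partial_t+v\cdot\nabla_x-F\cdot\nabla_v)h=0$.*

*Proof.* Fix a compact subset of $D\times\mathbb R^d$. Choose $\chi\in C_c^\infty(D)$ and $\theta\in C_c^\infty(\mathbb R)$ such that $f_n=\chi\,\theta(H_{V_n})h_n$ equals $h_n$ near that set. Let $W_n=\tilde\chi\,(V_n-F\cdot x)$, where $\tilde\chi\in C_c^\infty(B_2)$ equals $1$ near the spatial projection of $\operatorname{supp}\chi$. Then $\|W_n\|_{C^\alpha}\to0$.

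The $f_n$ are supported in a fixed compact set, and $\|f_n\|_1$ is bounded. Since $X_{V_n}H_{V_n}=0$, the norms $\|(\partial_t+X_{V_n})f_n\|_{-1}$ are bounded too. Now
$$Tf_n=(\partial_t+X_{V_n})f_n+F\cdot\nabla_vf_n+\nabla W_n\cdot\nabla_vf_n .$$
Lemma 5 gives $\|Tf_n\|_{Z'}\le C+o(1)\|Tf_n\|_{Z'}$, so $\|Tf_n\|_{Z'}$ is bounded. Lemma 6 gives precompactness. Lemma 5 then gives $\nabla W_n\cdot\nabla_vf_n\to0$ in $Z'$, which identifies the limit equation. A diagonal argument completes the proof. ∎

## 5. Proof of Theorem 1

Put $w=(1+|\nabla U|^2)^{1/2}$. Then $|\nabla(1/w)|\le|\nabla^2U|/w^2$. By tameness, the right side is bounded and tends to zero as $w\to\infty$.

### 5.1. Compact resolvent

Assume that $L_V$ has compact resolvent. Then $w(x)\to\infty$ as $|x|\to\infty$. Otherwise, since $1/w$ is Lipschitz, $V$ would have bounded oscillation on infinitely many disjoint balls of one fixed radius. Translates of a bump function would then contradict compactness.

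Consider the $h\in C_c^\infty$ with $\|h\|^2+\|K_Vh\|^2\le1$. By (1), the density
$$\mathcal Q(h)=(1+|v|^2)h^2+|\nabla_vh|^2+|K_Vh|^2$$
has $\nu$-integral at most $C_d$. Since $\nabla V$ is locally bounded, Lemma 6 and (1) show that this family is precompact in $L^2(\nu)$ on each set $\{|x|\le n\}$. So if $K_V$ does not have compact resolvent, there are $c_0>0$ and members $h_n$ with $\int_{|x|\ge n}h_n^2\,d\nu\ge c_0$.

Fix $A\ge1$ and let $r=A/w$. For large $n$, this function is at most $1$ and is $\frac1{100}$-Lipschitz on $\{|x|\ge n\}$. A Whitney cover of that set contains a ball $B=B(x_n,r_n)$ with
$$0<\int_{2B\times\mathbb R^d}\mathcal Q(h_n)\,d\nu\le C_1\int_{B\times\mathbb R^d}h_n^2\,d\nu .$$
Here $C_1$ depends only on $d$ and $c_0$.

Rescale by $x=x_n+r_ny$, keeping $v$ unchanged, and put $V_n(y)=V(x)-V(x_n)$. We have
$$r_n\to0,\qquad r_n|\nabla U(x_n)|\to A,\qquad r_n^2\sup_{2B}|\nabla^2U|\to0,\qquad r_n^\alpha[W]_\alpha\to0.$$
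So along a subsequence $V_n\to F\cdot y$ in $C^\alpha(B_2)$, with $|F|=A$. In the new variables $X_{V_n}h_n$ equals $r_n(K_Vh_n-Nh_n)$.

Normalize $h_n$ to have mass one over the unit ball, and apply Proposition 7 to these time-independent functions. The moment bound prevents loss of mass at large $v$. For the limit $h$, the measure $m=h^2e^{-F\cdot y}dy\,d\gamma$ satisfies
$$\int_{|y|<1}dm=1,\qquad\int_{|y|<2}(1+|v|^2)\,dm\le C_1 .$$
Its density is constant along the characteristics of $v\cdot\nabla_y-F\cdot\nabla_v$. Test this transport equation with $\chi(y)F\cdot v$, where $0\le\chi\in C_c^\infty(B_2)$ equals $1$ on the unit ball. The moment bound justifies the test, and we get
$$A^2\le|F|^2\int\chi\,dm=\int(v\cdot\nabla\chi)(F\cdot v)\,dm\le C_dC_1A .$$
This is false for large $A$, which proves (a).

### 5.2. Two Poincaré inequalities

We follow the space-time Poincaré strategy of [3, 8]. For a ball $B\subset\mathbb R^{1+d}$ put
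$$\Phi(B)=\inf_c\int_B\!\int(h-c)^2d\gamma\,dt\,dx,\qquad\mathcal E(B)=\int_B\!\int|\nabla_vh|^2d\gamma\,dt\,dx .$$

**Lemma 8.** *There are $\varepsilon_0\in(0,1)$ and $C$, depending only on $d$ and $\alpha$, with the following property. Let $B$ have radius $r\le1$, and let $r^\alpha[V]_\alpha\le\varepsilon_0$ on the spatial projection of $2B$. Then every smooth solution of $\partial_th+K_Vh=0$ on $2B\times\mathbb R^d$ with $\Phi(2B)<\infty$ satisfies $\Phi(B)\le C\mathcal E(2B)$.*

*Proof.* We first show that for each $\kappa>0$ there are $\varepsilon_0$ and $C$ such that
$$\Phi(B)\le\kappa\Phi(2B)+C\mathcal E(2B).\tag{4}$$
If not, take counterexamples with $\varepsilon_0=1/n$ and $C=n$. Rescale $(t,x)$ so that $B$ is the unit ball, subtract constants from $V$ and $h$, and normalize $\Phi(B)=1$. Then $V_n\to0$ in $C^\alpha(B_2)$. Over $2B$, the $h_n$ are bounded and $\nabla_vh_n\to0$ in $L^2(dt\,dx\,d\gamma)$. Also $(\partial_t+X_{V_n})h_n=-r_nNh_n$.

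By Proposition 7 and (1), a subsequence converges in $L^2(dt\,dx\,d\gamma)$ over $B$. The limit is independent of $v$ and solves $\partial_th+v\cdot\nabla_xh=0$, so it is constant. This contradicts $\Phi(B)=1$ and proves (4).

We remove the first term of (4) by Simon's absorption argument [20]. Let $\Phi^*=\sup\{\Phi(B'):2B'\subset2B\}$, which is finite. Take such a ball $B'$, of radius $r'$. Choose at most $C_d$ balls $B_i$ of radius $r'/4$, centred in $B'$, whose halves cover $B'$. When two half-balls meet, the full balls share a ball of radius $r'/8$. Comparing the optimal constants along chains gives $\Phi(B')\le C_d\sum\Phi(B_i)$.

Since $4B_i\subset2B$, inequality (4) yields $\Phi^*\le C_d'(\kappa\Phi^*+C\mathcal E(2B))$. Take $\kappa=1/(2C_d')$. ∎

**Lemma 9.** *If $U$ is tame and $\mu_U$ is finite and satisfies (P), then $\inf_c\|g-c\|\le C\|w^{-1}\nabla g\|$ for every smooth $g\in L^2(\mu_U)$. The norms are those of $L^2(\mu_U)$.*

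*Proof.* The elliptic estimate used here is as in [7]. For $u\in C_c^\infty$,
$$\int|\nabla U|^2u^2d\mu_U=\int(u^2\Delta U+2u\nabla U\cdot\nabla u)\,d\mu_U .$$
Tameness then gives $\|wu\|\le C(\|\nabla u\|+\|u\|)$. For $\phi\in C_c^\infty$, Bochner's identity gives
$$\|\nabla^2\phi\|^2=\|L_U\phi\|^2-\int\nabla^2U(\nabla\phi,\nabla\phi)\,d\mu_U\le\|L_U\phi\|^2+\varepsilon\|w\nabla\phi\|^2+C_\varepsilon\|\nabla\phi\|^2 .$$
By (P), $\|\nabla\phi\|\le C\|L_U\phi\|$. Taking $u=\partial_j\phi$ and $\varepsilon$ small, we get $\|w\nabla\phi\|\le C\|L_U\phi\|$. Hence $|\langle g,L_U\phi\rangle|\le C\|w^{-1}\nabla g\|\,\|L_U\phi\|$. The functions $L_U\phi$ are dense among the functions of mean zero. ∎

### 5.3. Decay

Assume (P) for $\mu_V$. Since $W$ is bounded, (P) holds for $\mu_U$, and the conclusion of Lemma 9 holds for $\mu_V$.

Let $0<t\le1$ and $h(s)=e^{-sK_V}h_0$, where $h_0\in D(K_V)$ has mean zero. Take a Whitney cover $(B_i,\chi_i)$ of $[t/3,2t/3]\times\mathbb R^d$ with radius function $r=c_1t/w(x)$. If $c_1$ is small, depending only on $U$, $\alpha$ and $\|W\|_{C^\alpha}$, then $r$ is admissible and $2B_i\subset(0,t)\times\mathbb R^d$. On $2B_i$ we also have
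$$r^\alpha[V]_\alpha\le Cc_1+Cc_1^\alpha[W]_\alpha\le\varepsilon_0 .$$
In particular $e^{-V}$ is comparable to a constant on $2B_i$.

Let $a_i$ be the optimal constant in $\Phi(B_i)$, and let $g=\sum a_i\chi_i$. For $t/3\le s\le2t/3$,
$$h-g=\sum\chi_i(h-a_i),\qquad\nabla_xg=\sum(a_i-h)\nabla_x\chi_i .$$
Lemma 8 and the bounded overlap give
$$\int_{t/3}^{2t/3}\big(\|h-g\|^2+\|r\nabla_xg\|^2\big)ds\le C\int_0^t\|\nabla_vh\|^2ds=\frac C2\big(\|h_0\|^2-\|h(t)\|^2\big).$$
Since $h(s)$ has mean zero, Lemma 9 gives $\|h(s)\|\le\|h-g\|+Ct^{-1}\|r\nabla_xg\|$. As $\|h(s)\|$ is nonincreasing, we obtain
$$t^3\|h(t)\|^2\le C\big(\|h_0\|^2-\|h(t)\|^2\big).$$
This is the upper bound in (b). At $t=1$ it implies hypocoercivity.

For the lower bound, let $h_0$ be a nonzero function in $C_c^\infty(\mathbb R^d_x)$ minus its mean. Then $h_0\in D(K_V^2)$ and $\nabla_vh_0=0$. Therefore
$$\|\nabla_vh(s)\|^2=\langle K_V(h(s)-h_0),h(s)-h_0\rangle\le s^2\|K_V^2h_0\|\,\|K_Vh_0\| .$$
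Integrating gives $\|h(t)\|^2\ge\|h_0\|^2-Ct^3$. ∎

## 6. Proof of Theorem 2

Let $d\ge2$ and $T=v\cdot\nabla_x$. We first analyse one scale of grooves, using the oscillating test function method of Murat and Tartar. We then show that the effects of many scales accumulate without bound.

### 6.1. One scale

Fix a ball $\Omega$ and numbers $R>1$ and $A\ge1$. Let
$$\mathcal A=\{1/R<|v|<R\},\qquad\mathcal U=\Omega\times\mathcal A,\qquad\Lambda=R^2+3 .$$
For small $\delta>0$ put
$$\eta=\delta^{1/2},\qquad\ell=A\delta^{3/4}.$$
Tile $\mathbb R^d$ by cubic cells of side $8\ell$. In the cell with centre $z$, write
$$x=z+\ell r\omega\quad(r\ge0,\ |\omega|=1),\qquad v_r=\omega\cdot v,\qquad\partial_\omega=\omega\cdot\nabla_v .$$

Fix $0\le\beta\in C_c^\infty(1/2,3)$ equal to $1$ on $[3/4,5/2]$. Define
$$W_\delta=\Lambda\delta\,\beta(r)\sin^2(\pi r/\delta)$$
on the cells contained in $\Omega$, and $W_\delta=0$ elsewhere. Then $W_\delta\in C_c^\infty(\Omega)$ and $\nabla W_\delta=W'\omega$ for a scalar function $W'$. We have
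$$0\le W_\delta\le C_R\delta,\qquad|W'|\le C_R/\ell,\qquad[W_\delta]_{4/7}\le C_R\delta^{3/7}\ell^{-4/7}=C_RA^{-4/7}.\tag{5}$$

In this subsection $\|\cdot\|$ is the Lebesgue $L^2(\mathcal U)$ norm. A *$V$-triple* is a triple $(\psi,q,f)$ with $\psi,\nabla_v\psi,q,f\in L^2(\mathcal U)$ and
$$X_V\psi=\operatorname{div}_vq+f\quad\text{in }\mathcal D'(\mathcal U).$$
Fix a radial $a\in C_c^\infty(\mathcal A)$ and $u\in C_c^\infty(\Omega;\mathbb R^d)$. Define the current
$$\mathcal J(\psi)=\int_{\mathcal U}\psi\,a(v)\,u(x)\cdot v\,dx\,dv .$$

**Lemma 10.** *There is $C_*>0$, depending only on $\Omega,R,A,a,u$, with the following property. Let $V\in C^\infty(\mathbb R^d)$. Along a sequence $\delta\to0$, let $(\psi_\delta,q_\delta,f_\delta)$ be $(V+W_\delta)$-triples with*
$$(\psi_\delta,\nabla_v\psi_\delta,q_\delta,f_\delta)\rightharpoonup(\psi,\nabla_v\psi,\tilde q,f)\quad\text{in }L^2(\mathcal U),$$
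$$\|\nabla_v(\psi_\delta-\psi)\|\to D_1,\qquad\|q_\delta-\tilde q\|\to D_2 .$$
*Then:*

*(i) $|\mathcal J(\psi)|\le C_*D_2$.*

*(ii) There is a $V$-triple $(\psi,q,f)$ with $\|q-\tilde q\|\le C_*D_1$.*

*Proof.* Constants $C$ depend only on the listed data. Bounds written $O(\cdot)$ or $o(\cdot)$ may also depend on $V$, on the sequence and on test functions.

We use the trace inequality on the hyperplanes $v_r=\text{const}$ in the following form. If $g\in H^1(\mathbb R^d_v)$ is supported in $|v|\le R$, then
$$\int|g(v)\rho(v_r)|\,dv\le C\|\rho\|_{L^1(-R,R)}\|g\|_{L^2}^{1/2}\|\nabla_vg\|_{L^2}^{1/2}.\tag{6}$$

**Step 1: $\psi_\delta$ is nearly constant in $x$ on cells.** Let $g=\chi(x)\theta(H_{W_\delta})\psi_\delta$. Choose the fixed cutoffs so that, for small $\delta$, $g$ has compact support in $\mathcal U$ and equals $\psi_\delta$ on a fixed neighbourhood of $\operatorname{supp}u\times\operatorname{supp}a$. Since $X_{W_\delta}H_{W_\delta}=0$,
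$$\|g\|_1=O(1),\qquad\|Tg-\operatorname{div}_v(g\nabla W_\delta)\|_{-1}=O(1).\tag{7}$$
In particular $\|Tg\|_{-1}=O(1/\ell)$.

By (3), a sequence bounded in $\|\cdot\|_1$ with $\|Tg\|_{-1}=o(k)$ satisfies $\|g_{\ge k}\|_0\to0$. We use this twice.

First take $k_1=\delta^{-1/2}/\ell$. Then $g^\flat=g_{<k_1}$ satisfies $\|g-g^\flat\|_0\to0$. Write
$$g\nabla W_\delta=(g-g^\flat)\nabla W_\delta+\nabla_x(W_\delta g^\flat)-W_\delta\nabla_xg^\flat .$$
This shows $\|(g\nabla W_\delta)_{<k_1}\|_0\le o(1/\ell)+O(\delta k_1)=o(1/\ell)$. The Fourier cutoff commutes with $T$, so (7) gives $\|Tg^\flat\|_{-1}=o(1/\ell)$.

Next choose $1\le k_2=o(1/\ell)$ with $\|Tg^\flat\|_{-1}=o(k_2)$. Then $\|g-g_{<k_2}\|_0\to0$ and $\ell\|\nabla_xg_{<k_2}\|_0\to0$. Let $\bar g$ be the average of $g$ in $x$ over each cell. Poincaré's inequality on cubes gives
$$\|g-\bar g\|_0\to0,\qquad\|\bar g\|_1=O(1).\tag{8}$$

**Step 2: trapped particles.** In a cell contained in $\Omega$, the potential $W_\delta$ is radial. So $X_{W_\delta}$ annihilates both the energy and $r^2(|v|^2-v_r^2)$, a multiple of the squared angular momentum. For integers $j$ with $r_j=j\delta\in[1,2]$, it therefore annihilates
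$$E_j=\frac1\delta\Big(H_{W_\delta}-\frac{r^2(|v|^2-v_r^2)}{2r_j^2}\Big).$$
For $r=r_j+\delta s$ with $|s|\le1/2$,
$$E_j=\frac{r^2}{r_j^2}\,\frac{v_r^2}{2\delta}+\Lambda\sin^2(\pi s)-|v|^2s\,\frac{r+r_j}{2r_j^2}.\tag{9}$$
If $|v|\le R$, the last term has modulus at most $R^2$. Hence $E_j\ge3$ at $s=\pm1/2$.

Take a smooth $0\le\vartheta\le1$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then
$$P=\eta^{-1}\sum_j1_{\{|r-r_j|<\delta/2\}}\,\vartheta(E_j)$$
is smooth for $|v|<R$, and $X_{W_\delta}P=0$. By (9), it is supported in $|v_r|\le C\eta$, with $|P|\le\eta^{-1}$ and $|\nabla_vP|\le C\eta^{-2}$.

Let $m_\delta(v)$ be the average of $P$ over a cell. Under the substitution $v_r=\eta p$, surface measure in $\omega$ becomes a constant times $\eta|v|^{-1}(1-\delta p^2/|v|^2)^{(d-3)/2}dp$. The sum over $j$ is a Riemann sum. Hence $m_\delta$ converges uniformly on $\mathcal A$ to
$$m(v)=\frac{c_d}{|v|}\int_1^2\!\int_{-1/2}^{1/2}\!\int_{\mathbb R}\vartheta\Big(\frac{p^2}2+\Lambda\sin^2(\pi s)-\frac{|v|^2s}r\Big)\,r^{d-1}\,dp\,ds\,dr .$$
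This function is smooth, radial and positive. Define $b$ by $b(|v|^2/2)=a(v)/m(v)$, extended by zero.

**Step 3: proof of (i).** On the cell with centre $z$, put
$$G=b(H_{W_\delta})\,P\;u(z)\cdot(x-z),\qquad J=X_{W_\delta}G=b(H_{W_\delta})\,P\;u(z)\cdot v .$$
Both are taken to be zero on cells with $u(z)=0$. For small $\delta$ all other cells lie in $\Omega$, and $G\in C_c^\infty(\mathcal U)$. The support of $G$ has measure $O(\eta)$, and
$$\|G\|\le C\ell\eta^{-1/2}\to0,\qquad\|\nabla_vG\|\le C\ell\eta^{-3/2}=CA .$$
In particular $\nabla_vG\rightharpoonup0$. Testing the equation for $\psi_\delta$ with $G$ gives
$$\int\psi_\delta J=\int q_\delta\cdot\nabla_vG-\int(f_\delta+\nabla V\cdot\nabla_v\psi_\delta)\,G=\int(q_\delta-\tilde q)\cdot\nabla_vG+o(1).$$
So $\limsup|\int\psi_\delta J|\le CD_2$.

On the other hand, $\int\psi_\delta J=\int gJ=\int\bar gJ+o(1)$ by (6) and (8). By (6) again, replacing $b(H_{W_\delta})$ with $b(|v|^2/2)$ costs $O(\delta)$. Integrating over each cell then gives
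$$\int\psi_\delta J=\int g\,b(|v|^2/2)\,m_\delta(v)\,u(z)\cdot v\,dx\,dv+o(1)\longrightarrow\mathcal J(\psi).$$
This proves (i).

**Step 4: proof of (ii).** Fix $\kappa\in C_c^\infty(\mathbb R)$ with $\kappa(s)=s$ near $0$, and let
$$\lambda(s)=\frac{1-\kappa'(s/\eta)}s .$$
This function is smooth, with $|\lambda|\le C(\eta+|s|)^{-1}$ and $|\lambda'|\le C(\eta+|s|)^{-2}$. For $\varphi\in C_c^\infty(\mathcal U)$ define the corrector
$$\varphi_\delta=W_\delta\,\lambda(v_r)\,\partial_\omega\varphi\in C_c^\infty(\mathcal U).$$
Then $\|\varphi_\delta\|+\|\nabla_v\varphi_\delta\|=O(\delta\eta^{-3/2})\to0$. Using $TW_\delta=W'v_r$, we compute
$$X_{W_\delta}(\varphi+\varphi_\delta)-T\varphi=-W'\kappa'(v_r/\eta)\,\partial_\omega\varphi+W_\delta\lambda'(v_r)(Tv_r)\,\partial_\omega\varphi+W_\delta\lambda(v_r)\,T\partial_\omega\varphi-W'\partial_\omega\varphi_\delta .$$
The right side equals $\partial_\omega S+S'$, where
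$$S=\big[-W'\eta\,\kappa(v_r/\eta)+W_\delta\lambda(v_r)(Tv_r-W')\big]\partial_\omega\varphi,$$
$$S'=W'\eta\,\kappa(v_r/\eta)\,\partial_\omega^2\varphi+W_\delta\lambda(v_r)\big[T\partial_\omega\varphi-\partial_\omega\big((Tv_r)\partial_\omega\varphi\big)\big].$$
Here $Tv_r=(|v|^2-v_r^2)/(\ell r)$, and $r\ge1/2$ on the support of $W_\delta$. So (5) gives
$$|S|\le C\rho\,|\nabla_v\varphi|,\qquad|S'|=O(\rho),\qquad\rho=\frac{\delta}{\ell(\eta+|v_r|)} .$$

For fixed $v\in\mathcal A$, the fraction of a cell on which $|v_r|\le s$ is at most $Cs$. So the cell average of $\rho^2$ is at most $C\delta^2/(\ell^2\eta)=CA^{-2}$. Since $\nabla_v\varphi$ is uniformly continuous, it follows that
$$\limsup\|S\|\le C\|\nabla_v\varphi\|.$$
Moreover $\int_{-R}^R\rho\,dv_r=O(\delta^{1/4}\log(1/\delta))\to0$. Hence $S\to0$ in $L^1$, and so $\omega S\rightharpoonup0$ in $L^2$. Applying (6) to $\psi_\delta$ times a cutoff equal to $1$ on $\operatorname{supp}\varphi$, we also get $\int\psi_\delta S'\to0$.

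Test the equation for $\psi_\delta$ with $\varphi+\varphi_\delta$ and pass to the limit:
$$\int\big(\psi X_V\varphi-\tilde q\cdot\nabla_v\varphi+f\varphi\big)=\lim\int S\,\partial_\omega\psi_\delta=\lim\int S\,\partial_\omega(\psi_\delta-\psi).$$
The right side has modulus at most $CD_1\|\nabla_v\varphi\|$. By the Riesz representation theorem, the left side equals $\int q'\cdot\nabla_v\varphi$ for some $q'$ with $\|q'\|\le CD_1$. Take $q=\tilde q+q'$. ∎

### 6.2. Many scales

**Proposition 11.** *Let $U$ be smooth, $\Omega_0$ a ball and $0<\varepsilon<1$. There are $W\in C_c^\infty(\Omega_0)$ with $\|W\|_{C^{4/7}}<\varepsilon$ and $h\in C_c^\infty(\Omega_0\times\mathbb R^d)$ such that, for $V=U+W$,*
$$\|K_Vh\|_{L^2(\nu)}<\varepsilon\|h\|_{L^2(\nu)}.$$

*Proof.* Suppose not.

**Step 1: bounded solutions that carry a current.** For each admissible $W$, reflection in $v$ gives $\|K_V^\dagger h\|\ge\varepsilon\|h\|$ on $C_c^\infty(\Omega_0\times\mathbb R^d)$. So the functional $K_V^\dagger h\mapsto\int h\,d\nu$ is well defined and bounded. By the Riesz representation theorem there is $\psi$ with
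$$K_V\psi=1\ \text{ on }\Omega_0\times\mathbb R^d,\qquad\int_{\Omega_0}\!\int\psi^2\,d\gamma\,dx\le C_0,$$
where $C_0$ is independent of $W$. By hypoellipticity, $\psi$ is smooth.

Let $\Omega=\frac12\Omega_0$. Choose $0\le\chi\in C_c^\infty(\Omega)$ with $\int\chi e^{-U}=1$, and put $u=-e^{-U}\nabla\chi$. Test the equation with $\chi(x)$, using a cutoff in $v$ that tends to $1$. This gives
$$\iint\psi\,u\cdot v\;e^{-W}d\gamma\,dx=\int\chi\,e^{-U-W}dx .$$
Let $a$ be the Gaussian density times a radial cutoff in $C_c^\infty(\mathcal A)$. By Cauchy–Schwarz, we can fix $R$, this cutoff and $\varepsilon'\in(0,\varepsilon/2)$ so that $\mathcal J(\psi)\ge1/2$ for every $W$ in
$$\mathcal W=\{W\in C_c^\infty(\Omega):\ \sup|W|<\varepsilon',\ [W]_{4/7}<\varepsilon'\}.$$

Next take $\zeta=\chi_0(x)\theta(H_V)$, with fixed $\chi_0\in C_c^\infty(\Omega_0)$ and $\theta\in C_c^\infty(\mathbb R)$ such that $\zeta=1$ on $\mathcal U$ for all $W\in\mathcal W$. Testing with $\zeta^2\psi$ gives
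$$\int\zeta^2|\nabla_v\psi|^2d\nu=\int\big(\zeta^2\psi+\psi^2\zeta X_V\zeta-2\zeta\psi\,\nabla_v\zeta\cdot\nabla_v\psi\big)d\nu .$$
Both $X_V\zeta=\theta(H_V)\,v\cdot\nabla\chi_0$ and $\nabla_v\zeta$ are bounded uniformly in $W$. So $\nabla_v\psi$ is uniformly bounded in $L^2(\mathcal U)$. Thus $(\psi,\nabla_v\psi,1-v\cdot\nabla_v\psi)$ is a $(U+W)$-triple whose entries have $L^2(\mathcal U)$ norm at most some $M$, independent of $W\in\mathcal W$.

**Step 2: adding a scale.** Fix $A$ so that $C_RA^{-4/7}<\varepsilon'$ in (5). For each $W\in\mathcal W$, we have $W+W_\delta\in\mathcal W$ when $\delta$ is small. Indeed, at distances at most $\delta^{1/2}$ the Hölder quotients of the smooth function $W$ are $o(1)$. At larger distances those of $W_\delta$ are $O(\delta^{5/7})$.

**Step 3: a cost that must increase.** Let $C_*$ be given by Lemma 10. Put $c=1/(2C_*)$ and $\tau=c^2/C_*^2$. Norms are now those of $L^2(\mathcal U)$. Call a triple *good* if $\|\psi\|\le M$, $\|f\|\le M$ and $\mathcal J(\psi)\ge1/2$. Define
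$$\Theta(W)=\inf\Big\{\|\nabla_v\psi\|^2+\tau\log\sqrt{1+\|q\|^2}\ :\ (\psi,q,f)\text{ is a good }(U+W)\text{-triple}\Big\}.$$
By Step 1, $\Theta^*=\sup_{\mathcal W}\Theta$ is finite.

Fix $W\in\mathcal W$. By Step 2, for small $\delta$ there are good $(U+W+W_\delta)$-triples $(\psi_\delta,q_\delta,f_\delta)$ of cost at most $\Theta^*+\delta$. They are bounded. Pass to a sequence satisfying the hypotheses of Lemma 10 with $V=U+W$, along which
$$\|\nabla_v\psi_\delta\|^2\to E,\qquad\sqrt{1+\|q_\delta\|^2}\to Q .$$
Then $E+\tau\log Q\le\Theta^*$, and in particular $Q\le e^{\Theta^*/\tau}$.

The triple $(\psi,q,f)$ from Lemma 10(ii) is good, because the three defining conditions pass to weak limits. So Lemma 10(i) gives $D_2\ge c$. Weak convergence gives $\|\nabla_v\psi\|^2=E-D_1^2$ and $1+\|\tilde q\|^2=Q^2-D_2^2$. Hence
$$\sqrt{1+\|q\|^2}\le\sqrt{Q^2-D_2^2}+C_*D_1\le Q\Big(1-\frac{c^2}{2Q^2}+\frac{C_*D_1}Q\Big).$$
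Using $\log(1+s)\le s$, and then maximizing over $D_1$, we obtain
$$\Theta(W)\le\Theta^*-D_1^2+\frac{\tau C_*D_1}Q-\frac{\tau c^2}{2Q^2}\le\Theta^*-\frac{\tau c^2}{4Q^2}\le\Theta^*-\frac{\tau c^2}4e^{-2\Theta^*/\tau}.$$
The right side is independent of $W$ and strictly less than $\Theta^*$. This contradicts the definition of $\Theta^*$. ∎

### 6.3. Conclusion

We may assume $\varepsilon<1$. For each $n\ge1$, apply Proposition 11 in the ball $B(3ne_1,1)$ with $2^{-n}\varepsilon$ in place of $\varepsilon$. This gives $W_n$ and $h_n$.

The locally finite sum $W=\sum W_n$ is smooth, and $\|W\|_{C^{4/7}}<\varepsilon$. It agrees with $W_n$ near the support of $h_n$. After normalization the $h_n$ are orthonormal, and $\|K_{U+W}h_n\|<2^{-n}$. So the resolvent is not compact. When $\mu_V$ is finite, $\|e^{-tK_V}\|_\perp=1$ follows as at the end of Section 3. This proves Theorem 2. ∎
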